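\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Sidorenko's inequality and large girth]{Sidorenko's inequality, the Bethe bound\\ and regular graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sidorenko's conjecture is now known to be false. We prove that for every fixed target graph it holds asymptotically, in a stronger and sharp form, for regular bipartite graphs of large girth. For a weighted graph $G=(a_{ij})$ and $d\geq 3$ let
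$$\Phi_d(G)=\max_{\pi_1,\pi_2}\Big(\sum_{i,j}a_{ij}\big(\pi_1(i)\pi_2(j)\big)^{1-1/d}\Big)^{d/2},$$
where $\pi_1,\pi_2$ are probability distributions on $V(G)$. We show that every $d$-regular bipartite graph $H$ satisfies
$$\hom(H,G)^{1/v(H)}\geq \Phi_d(G)-o(1)$$
as the girth of $H$ tends to infinity. Random regular bipartite graphs show that the constant is best possible for every $G$ and $d$. No assumption is made on the target, and hard constraints are allowed. In particular, if $G$ is a non-regular graph, then Sidorenko's inequality holds exactly for all regular bipartite graphs whose girth is large enough in terms of $G$.
\end{abstract}

\maketitle

\section{Introduction}

We write $v(H)$ for the order and $e(H)$ for the size of a graph $H$. A \emph{weighted graph} $G$ on $q$ vertices is a non-zero symmetric $q\times q$ matrix $(a_{ij})$ with non-negative entries, and
$$\hom(H,G)=\sum_{x:V(H)\to \{1,\dots,q\}}\ \prod_{uv\in E(H)}a_{x_ux_v}.$$
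For an ordinary graph $G$, possibly with loops, this counts the homomorphisms from $H$ to $G$. In general it is the partition function of a spin system. When $H$ is regular, vertex weights can be absorbed into the matrix.

Sidorenko \cite{Si} conjectured that
\begin{equation}\label{eq:sid}
\hom(H,G)\geq q^{v(H)}\left(\frac{\hom(K_2,G)}{q^2}\right)^{e(H)}
\end{equation}
whenever $H$ is bipartite. A counterexample with $35$ vertices was found recently \cite{O}, so the question is now how much of the conjecture survives. Csikv\'ari and Lin \cite{CL} studied \eqref{eq:sid} for a fixed target, and proved it for the targets that encode proper colorings, independent sets and Widom--Rowlinson configurations. Using \cite{BG}, they also showed that for $q\geq d+1$ their bound is the exact infimum of $\hom(H,K_q)^{1/v(H)}$ over $d$-regular bipartite graphs, and that graphs of large girth approach it.

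For a general target, \eqref{eq:sid} does not give the right constant. The natural candidate is the \emph{Bethe value}
\begin{equation}\label{eq:phi}
\Phi_d(G)=\max_{\pi_1,\pi_2}\Big(\sum_{i,j}a_{ij}\big(\pi_1(i)\pi_2(j)\big)^{1-1/d}\Big)^{d/2},
\end{equation}
the maximum being over pairs of probability distributions on $V(G)$. For a $d$-regular $H$, uniform distributions give exactly the $v(H)$-th root of the right side of \eqref{eq:sid}. Our main result is that, at large girth, the Bethe value is an asymptotic lower bound for every target.

\begin{Th}\label{main}
Let $G$ be a weighted graph, $d\geq 3$ and $0<\varepsilon<1$. There is a $g$ such that every $d$-regular bipartite graph $H$ of girth at least $g$ satisfies
$$\hom(H,G)\geq \big((1-\varepsilon)\,\Phi_d(G)\big)^{v(H)}.$$
\end{Th}

Let $\mathcal{G}^b_{d,g}$ be the family of $d$-regular bipartite graphs of girth at least $g$. Csikv\'ari \cite{C} introduced the limit below as the value of the homomorphism count on the infinite bipartite $d$-regular tree, and raised the problem of determining it.

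\begin{Cor}\label{value}
For every weighted graph $G$ and every $d\geq 3$,
$$\lim_{g\to\infty}\ \inf_{H\in\mathcal{G}^b_{d,g}}\hom(H,G)^{1/v(H)}=\Phi_d(G).$$
\end{Cor}

The upper bound comes from random graphs. Thus, among regular bipartite graphs of large girth, the random ones asymptotically minimize the number of homomorphisms into every target. For Sidorenko's inequality we get the following, with a girth bound that does not depend on the degree.

\begin{Cor}\label{sido}
Let $G$ be a graph with $q$ vertices and at least one edge, with loops allowed, and let $0<\varepsilon<1$. There is a $g=g(G,\varepsilon)$ such that every regular bipartite graph $H$ of girth at least $g$ satisfies
$$\hom(H,G)\geq (1-\varepsilon)^{v(H)}q^{v(H)}\left(\frac{\hom(K_2,G)}{q^2}\right)^{e(H)}.$$
If $G$ is not regular, that is, its row sums are not all equal, then \eqref{eq:sid} itself holds for all regular bipartite graphs of girth at least some $g(G)$.
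\end{Cor}

Earlier results of this kind concern special targets or random graphs $H$. Ruozzi \cite{R1,R2} proved the Bethe lower bound, with no girth assumption, for log-supermodular models and for some others, including the ferromagnetic Potts model. The papers \cite{C,CRS} treat further classes and discuss the connection with \eqref{eq:sid}. Convergence to the Bethe value along regular bipartite graphs of growing girth is known for two-spin systems \cite{DM,SS}, for the ferromagnetic Potts model \cite{DMSS,BBC}, and for colorings with $q\geq d+1$ \cite{BG}. For arbitrary targets, Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} expressed the first moment on random regular bipartite graphs by the matrix norm \eqref{eq:phi}, and showed that the second moment has the matching exponential rate. The approximate Sidorenko inequality of Conlon, Fox and Sudakov \cite{CFS} holds for all targets and all bipartite $H$, but for bounded degree it loses an exponential factor that does not disappear with the girth.

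A general target satisfies no correlation inequality, and it may have many Gibbs measures on the tree. We use only the maximality in \eqref{eq:phi}, which is a hypercontractive inequality for an associated Markov chain on the tree. A continuity argument then shows that local algorithms can approximate this chain without losing entropy. Their output may violate a few hard constraints, and we repair these with the Lov\'asz local lemma. The proof uses compactness and gives no explicit value of $g$.
\bigskip

\noindent\textbf{Notation.} We write $\Ent$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy, with natural logarithms. Let $T$ be the infinite $d$-regular tree. Every $d$-regular bipartite graph, including $T$, is given with its sides numbered $1,2$ and with a proper $d$-edge-coloring, which exists by K\H{o}nig's theorem. Let $B_r(v)$ be the ball of radius $r$ around $v$, and let $B_r(uv)=B_r(u)\cup B_r(v)$. If the girth exceeds $2r+1$, the colors identify $B_r(v)$ with a ball of $T$, whose size we denote by $|B_r|$. \emph{Invariance} refers to the automorphisms of $T$ that preserve sides and colors. They have two vertex orbits and $d$ edge orbits, and $\avg_v$, $\avg_e$ denote averages over these orbits.

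An \emph{arc} $e=(u,v)$ is an oriented edge with tail $u$ and head $v$. Its \emph{children} are the $d-1$ arcs $(w,u)$ with $w\neq v$, and iterating gives its \emph{descendants} at each depth. Two descendants are \emph{incomparable} if neither descends from the other. The \emph{branch} $T_e$ is the component of $u$ in $T-uv$. In finite graphs we use these notions only at depths much smaller than the girth.
\bigskip

\noindent\textbf{Organization.} Section~2 introduces the Markov chain. Section~3 approximates it by local algorithms. Section~4 deals with hard constraints and proves the three results above. Section~5 lists the questions that remain open.

\section{The optimal Markov chain}

This section collects the consequences of maximality in \eqref{eq:phi}. Put $p=d/(d-1)$, fix a maximizing pair $\pi_1,\pi_2$ with supports $\Omega_1,\Omega_2$, and let $M=\Phi_d(G)^{2/d}$. Define
$$W(i,j)=\frac{a_{ij}}{M\,(\pi_1(i)\pi_2(j))^{1/d}}\qquad (i\in\Omega_1,\ j\in\Omega_2).$$
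All norms and inner products of functions on $\Omega_k$ are taken with respect to $\pi_k$. Substituting distributions proportional to $\pi_1f_1^p$ and $\pi_2f_2^p$ into \eqref{eq:phi}, we get
\begin{equation}\label{eq:hyper}
\sum_{i,j}\pi_1(i)\pi_2(j)W(i,j)f_1(i)f_2(j)\leq \|f_1\|_p\|f_2\|_p\qquad (f_1,f_2\geq 0).
\end{equation}
Equality holds at $f_1=f_2=1$, and differentiating there gives
\begin{equation}\label{eq:marg}
\sum_j\pi_2(j)W(i,j)=1,\qquad \sum_i\pi_1(i)W(i,j)=1.
\end{equation}

For a vertex $v$ on side $k$ write $\pi_v=\pi_k$ and $\Omega_v=\Omega_k$. A \emph{configuration} $x$ gives each vertex a spin $x_v\in\Omega_v$. In expressions such as $W(x_u,x_v)$, the spin from side $1$ is understood to come first. For $0\leq t\leq 1$ put
$$W_t=1-t+tW,\qquad w_t(x)=\prod_v\pi_v(x_v)\prod_{uv}W_t(x_u,x_v).$$
If $H$ is $d$-regular and bipartite, the powers of $\pi_v$ in $w_1$ cancel, so
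\begin{equation}\label{eq:Z}
\hom(H,G)\geq \Phi_d(G)^{v(H)}Z(H),\qquad\text{where}\quad Z(H)=\sum_xw_1(x).
\end{equation}
By \eqref{eq:marg}, $w_t$ defines consistent probability distributions on the finite subtrees of $T$. Let $\mu_t$ be the resulting Markov chain on $T$. Its law on an edge is $\theta_t(i,j)=\pi_1(i)\pi_2(j)W_t(i,j)$. For an arc $(u,v)$ we also regard $W_t$ as the operator
$$(W_tf)(y)=\sum_{z\in\Omega_u}\pi_u(z)W_t(z,y)f(z)\qquad(y\in\Omega_v).$$

Both parts of the next lemma are standard consequences of hypercontractivity; see \cite{AG}, and compare the stability analysis in \cite{GSV}.

\begin{Lemma}\label{basic}
{\rm (a)} Every distribution $\rho$ on $\Omega_1\times\Omega_2$, with marginals $\rho_1,\rho_2$, satisfies
$$D(\rho\|\theta_t)\geq \frac1p\big(D(\rho_1\|\pi_1)+D(\rho_2\|\pi_2)\big).$$
If $t<1$, equality holds only for $\rho=\theta_t$.

{\rm (b)} If $f$ has mean zero, then $\|W_tf\|_2\leq \frac{t}{d-1}\|f\|_2$.
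\end{Lemma}

\begin{proof}
(a) We may assume that the left side is finite. Let $f_k=(\rho_k/\pi_k)^{1/p}$, so that $\|f_k\|_p=1$. By Jensen's inequality and \eqref{eq:hyper}, the right side minus the left side is
$$\E_\rho\ln\frac{f_1f_2\theta_t}{\rho}\leq \ln\E_{\theta_t}[f_1f_2]\leq \ln\big((1-t)\|f_1\|_1\|f_2\|_1+t\big)\leq 0.$$
If $t<1$, equality forces $\|f_k\|_1=\|f_k\|_p$, so $f_k=1$ and $D(\rho\|\theta_t)=0$.

(b) Let $f_1,f_2$ have mean zero and $L^2$-norm one. Apply \eqref{eq:hyper} to $1+zf_1$ and $1+zf_2$, and compare the coefficients of $z^2$ as $z\to0$. This gives $\langle Wf_1,f_2\rangle\leq p-1=1/(d-1)$. Finally, $W_t=tW$ on functions of mean zero.
\end{proof}

For a configuration $x$ on $T$ and an arc $e=(u,v)$, define the \emph{messages} $h_e^r$ by $h_e^0=W_t(x_u,\cdot)$ and
\begin{equation}\label{eq:bp}
h_e^{r}=W_tm_e^{r},\qquad m_e^{r}=\frac{\prod_c h_c^{r-1}}{\E_{\pi_u}\prod_c h_c^{r-1}},
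\end{equation}
where $c$ runs over the children of $e$. They are defined for every $x$ if $t<1$, and $\mu_1$-almost surely if $t=1$. Each message has $\pi_v$-mean one and takes values in $[1-t,\max W]$. It depends only on the vector $\xi_e^r$ of spins in $T_e$ at distance $r$ from $u$. For $X\sim\mu_t$, induction on $r$ gives
\begin{equation}\label{eq:lik}
h_e^r(y)=\frac{\P(\xi_e^r\mid X_v=y)}{\P(\xi_e^r)}.
\end{equation}

\begin{Lemma}\label{nonrec}
For every $t\in[0,1]$ and every arc $e$, we have $h_e^r\to1$ in $\mu_t$-probability as $r\to\infty$.
\end{Lemma}

\begin{proof}
Let $e=(u,v)$ have its tail on side $k$, and let $c,c'$ be two of its children. Put $b_r(k)=I(X_u;\xi_e^r)$ and $i_r(k)=I(\xi_c^r;\xi_{c'}^r)$. Apply Lemma~\ref{basic}(a) to the law of $(X_u,X_v)$ given $\xi_e^r$, and take expectations. Since $I(X_u,X_v;\xi_e^r)=b_r(k)$ by the Markov property, we get $I(X_v;\xi_e^r)\leq b_r(k)/(d-1)$. The branches of the children are independent given $X_u$, so
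$$b_{r+1}(k)\leq (d-1)I(X_u;\xi_c^r)-i_r(k)\leq b_r(3-k)-i_r(k).$$
Summing over $k$ and $r$ shows that $i_r(k)\to0$.

By \eqref{eq:lik}, the joint law of $\xi_c^r$ and $\xi_{c'}^r$ has density $1+\langle h_c^r-1,h_{c'}^r-1\rangle$ with respect to the product of its marginals. Let $h,h'$ be independent copies of $h_c^r$. Pinsker's inequality and the boundedness of the messages give $\E\langle h-1,h'-1\rangle^2\to0$. As $\E h=1$, this is the squared Hilbert--Schmidt norm of the covariance operator of $h$. The dimension is finite, so the trace $\E\|h-1\|_2^2$ also tends to zero. Every arc is a child of some arc, and the lemma follows.
\end{proof}

\section{Local rules}

Here we show that local algorithms approximate $\mu_1$ with the correct entropy.

Give the vertices independent uniform labels from $[0,1]$. A \emph{local rule} $\varphi$ of radius $R$ consists of two measurable functions, one for each side, that compute the spin of $v$ from the labels in $B_R(v)$. On $T$ it produces an invariant law $\nu_\varphi$. On a graph $H$ of large girth it produces a random configuration $X^H$, whose law on each ball of a given radius agrees with $\nu_\varphi$. Put
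$$s(\varphi)=\lim_{g\to\infty}\ \inf_{H\in\mathcal{G}^b_{d,g}}\frac{\Ent(X^H)}{v(H)},$$
where the infimum also runs over the choices of sides and edge colors. Let $\K$ be the closure of the set of pairs $(\nu_\varphi,s(\varphi))$, with the weak topology on laws. It is compact. Define
$$U_t(\nu)=\avg_v\E_\nu\ln\pi_v(X_v)+\frac d2\avg_{e=uv}\E_\nu\ln W_t(X_u,X_v),$$
so that $\E\ln w_t(X^H)=v(H)U_t(\nu_\varphi)$ when the girth is large. Put $s^*=-U_1(\mu_1)$, which is finite.

\begin{Th}\label{local}
We have $(\mu_1,s^*)\in\K$.
\end{Th}

For $0\leq t<1$ let
$$\psi(t)=\max_{(\nu,s)\in\K}\big(s+U_t(\nu)\big).$$
This function is continuous, and choosing the spins independently from the $\pi_v$ shows that $\psi(0)\geq0$. We will prove that $\psi$ vanishes identically.

A local rule can be run on a random graph, and this restricts what it can do. This idea and the functionals $F_r$ below come from the work of Bowen \cite{B1,B2} and of Backhausz and Szegedy \cite{BS}. Let $\mathbf H_n$ be the union of $d$ independent uniform perfect matchings, one of each color, between two sets of size $n/2$. We need three standard facts.
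\medskip

\noindent (R1) For each $g$, the probability that $\mathbf H_n$ is simple with girth at least $g$ has a positive limit. Indeed, the numbers of short cycles converge to independent Poisson variables \cite{MWW}.
\medskip

\noindent (R2) Label the vertices by letters from a fixed finite alphabet. Prescribe the empirical laws $\rho^1,\dots,\rho^d$ of the pairs of letters on the $d$ matchings, with common marginals $\rho_1,\rho_2$. By Stirling's formula, the expected number of such labelings is at most
$$n^{O(1)}\exp\Big(\frac n2\Big[\sum_{k=1}^d\Ent(\rho^k)-(d-1)\big(\Ent(\rho_1)+\Ent(\rho_2)\big)\Big]\Big).$$

\noindent (R3) Let $A_0=2^{d+5}$ and $0<c\leq1$. With probability tending to one, every set of $k\leq A_0^{-1/c}n$ vertices spans at most $(1+c)k$ edges. Indeed, the probability of failure is at most
$$\sum_k\binom nk2^{dk}\Big(\frac{2k}n\Big)^{(1+c)k}\leq\sum_k\Big(\frac{A_0}2\Big(\frac kn\Big)^c\Big)^k\to0.$$

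For an invariant law $\nu$ put
$$V_r=\avg_v\Ent(X_{B_r(v)}),\qquad E_r=\avg_e\Ent(X_{B_r(e)}),\qquad F_r(\nu)=\frac d2E_r-(d-1)V_r.$$
The \emph{density} of an invariant random vertex set $K$ is $\avg_v\P(v\in K)$.

\begin{Lemma}\label{typical}
Let $(\nu,s)\in\K$.

{\rm (a)} We have $s\leq F_r(\nu)$ for every $r\geq 0$.

{\rm (b)} Let $0<c\leq1$, and let $K\subseteq V(T)$ be an equivariant measurable function of $X\sim\nu$, of density $\kappa<A_0^{-1/c}$. Then $\frac d2\avg_e\P(e\subseteq K)\leq(1+c)\kappa$.
\end{Lemma}

\begin{proof}
In (b) we may assume, by approximation in probability, that the event $v\in K$ depends on the spins in a bounded ball. By continuity it then suffices to prove both parts for $(\nu,s)=(\nu_\varphi,s(\varphi))$. Run $\varphi$ on an $n$-vertex graph $H$ of sufficiently large girth. By Chebyshev's inequality, the frequency of each local pattern in $X^H$ is within $o(1)$ of its $\nu$-probability, with probability $1-o(1)$ as $n\to\infty$. Part (b) now follows from (R1) and (R3).

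For (a), use the restriction of the configuration to $B_r(v)$ as the letter of $v$. The configurations with nearly correct pair frequencies carry probability $1-o(1)$, so there are at least $\exp(\Ent(X^H)-o(n))$ of them. By (R2), the expected number of labelings of $\mathbf H_n$ with such frequencies is at most $\exp(nF_r(\nu)+o(n))$. Together with (R1), this proves (a).
\end{proof}

\begin{Lemma}\label{unique}
Let $t<1$ and $(\nu,s)\in\K$. Then $s+U_t(\nu)\leq0$, and equality implies $\nu=\mu_t$.
\end{Lemma}

\begin{proof}
Let $\nu_e$ and $\nu_1,\nu_2$ be the edge and vertex marginals of $\nu$. Expanding the definitions gives
$$F_0(\nu)+U_t(\nu)=-\frac d2\avg_e\Big[D(\nu_e\|\theta_t)-\frac1p\big(D(\nu_1\|\pi_1)+D(\nu_2\|\pi_2)\big)\Big].$$
The inequality follows from Lemmas~\ref{basic}(a) and \ref{typical}(a). If equality holds, then $s=F_0(\nu)$ and every $\nu_e$ equals $\theta_t$.

The ball $B_{r+1}(v)$ is the union of the $d$ sets $B_r(e)$ with $v\in e$, and any two of these meet in $B_r(v)$. The set $B_{r+1}(uv)$ is the union of $B_{r+1}(u)$ and $B_{r+1}(v)$, which meet in $B_r(uv)$. Hence
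$$V_{r+1}\leq dE_r-(d-1)V_r,\qquad E_{r+1}\leq2V_{r+1}-E_r,$$
and so $F_{r+1}\leq V_{r+1}-\frac d2E_r\leq F_r$. Since $F_r\geq s=F_0$ for all $r$, these are all equalities. Therefore, in each of the two decompositions, the parts are conditionally independent given their intersection. This determines $\nu$ recursively from its edge marginals. The chain $\mu_t$ has the same conditional independence properties and the same edge marginals, so $\nu=\mu_t$.
\end{proof}

For $t<1$, call a law \emph{$t$-Gibbs} if the conditional distribution of the spins in any finite set, given all other spins, is proportional to the product of the factors of $w_t$ that involve this set. The next lemma adapts to local rules the classical fact that Glauber dynamics improves the free energy \cite{Ho,Sh}.

\begin{Lemma}\label{gibbs}
If $(\nu,s)\in\K$ attains $\psi(t)$, then $\nu$ is $t$-Gibbs.
\end{Lemma}

\begin{proof}
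Let $\gamma_v(y\mid x)$ be the distribution proportional to $\pi_v(y)\prod_{u\sim v}W_t(x_u,y)$. For $r\geq1$ put
$$\Delta_v(\nu)=-\Ent\big(X_v\mid X_{B_r(v)\setminus\{v\}}\big)-\E\ln\gamma_v(X_v\mid X).$$
This is a conditional relative entropy, so it is non-negative. It is continuous in $\nu$.

From a rule $\varphi$ we build a rule $\varphi'$. Split each label into several independent ones, and use one of them to run $\varphi$. Let $J$ be the set of vertices $v$ whose second label is the largest in $B_r(v)$. Then resample the spins in $J$ independently from the distributions $\gamma_v$.

Fix $J$ in a graph of large girth. Its vertices have pairwise distances greater than $r$. Thus $\ln w_t(x)=Q(x_{J^c})+\sum_{v\in J}\ln\gamma_v(x_v\mid x)$ for some function $Q$. After resampling, the quantity $\Ent(X)+\E\ln w_t(X)$ equals $\Ent(X_{J^c})+\E Q(X_{J^c})$. Before resampling it was smaller by at least $\sum_{v\in J}\Delta_v(\nu_\varphi)$, by the chain rule. Averaging over $J$ and using the concavity of entropy, we get
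$$\psi(t)\geq s(\varphi')+U_t(\nu_{\varphi'})\geq s(\varphi)+U_t(\nu_\varphi)+\frac{\avg_v\Delta_v(\nu_\varphi)}{|B_r|}.$$
Letting $(\nu_\varphi,s(\varphi))\to(\nu,s)$ shows that $\Delta_v(\nu)=0$ for all $v$ and $r$. By martingale convergence, the law of $X_v$ given all other spins is $\gamma_v$. Since $W_t>0$, these one-vertex conditional laws determine those of all finite sets.
\end{proof}

The key step is that $\mu_t$ is isolated among the Gibbs laws that local rules can reach.

\begin{Lemma}\label{rigid}
Let $t_j\to t<1$ and $(\nu_j,s_j)\in\K$. If $\nu_j$ is $t_j$-Gibbs and $\nu_j\to\mu_t$, then $\nu_j=\mu_{t_j}$ for all large $j$.
\end{Lemma}

\begin{proof}
We may assume that $t_j\leq t_0<1$ for all $j$. The constants below depend on $t_0$, $W$ and $d$, but not on $j$. Write $|h|=\|h-1\|_2$.

Let $m$ be the normalized product of messages $h_1,\dots,h_{d-1}$, as in \eqref{eq:bp}. It is a smooth function of the $h_i$ on a compact convex set. Its linearization at $(1,\dots,1)$ is $1+\sum_i(h_i-1)$, and it equals $h_1$ when the other messages equal $1$. Hence, for some $C$,
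$$|m|\leq\sum_i|h_i|+C\max_i|h_i|^2\qquad\text{and}\qquad |m|\leq|h_1|+C\max_{i\geq2}|h_i|.$$
Fix $\lambda\in(t_0,1)$. By Lemma~\ref{basic}(b), there is an $\eta>0$ such that $h=W_{t_j}m$ satisfies
\begin{align}
|h|&\leq\lambda\max_i|h_i| &&\text{if }\max_i|h_i|\leq\eta,\label{eq:c1}\\
|h|&\leq\lambda|h_1|+C\max_{i\geq2}|h_i| &&\text{always.}\label{eq:c2}
\end{align}

Let $X\sim\nu_j$, and compute the messages with parameter $t_j$. Let $P^r$ be the law of $(X_u,X_v)$ given the spins outside $B_{r-1}(uv)$. By the Gibbs property, $P^r(z,y)$ is proportional to $m^r_{(u,v)}(z)\,\theta_{t_j}(z,y)\,m^r_{(v,u)}(y)$. All factors are bounded away from zero and infinity, so both functions $m^r$ are uniformly Lipschitz functions of $P^r$. By reverse martingale convergence, $P^r$ has an almost sure limit $P^\infty$. Hence the messages converge to limits $h_e$, and these satisfy the recursion \eqref{eq:bp}. Moreover,
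$$\limsup_{j\to\infty}\E_{\nu_j}\|P^\infty-\theta_{t_j}\|_{\rm TV}\leq\lim_{j\to\infty}\E_{\nu_j}\|P^r-\theta_{t_j}\|_{\rm TV}=\E_{\mu_t}\|P^r-\theta_t\|_{\rm TV}.$$
The right side tends to zero as $r\to\infty$ by Lemma~\ref{nonrec}. Call an arc \emph{heavy} if $|h_e|>\eta$. We have shown that $\nu_j(e\text{ is heavy})\to0$.

We claim that, for a suitable constant $L$, every heavy arc has at least two heavy descendants at depth $L$. Suppose that $e$ has at most one. Choose a descending path $e=e_0,\dots,e_L$ that ends in this descendant if it exists. By \eqref{eq:c1}, every descendant at depth $k\leq L$ off this path has $|h|\leq\lambda^{L-k}\eta$. So \eqref{eq:c2} gives $|h_{e_k}|\leq\lambda|h_{e_{k+1}}|+C\lambda^{L-k-1}\eta$, and
$$|h_e|\leq\lambda^L\max W+CL\lambda^{L-1}\eta\leq\eta$$
if $L$ is large. This proves the claim.

Let $F$ be the undirected union of all descending paths from a heavy arc to a heavy descendant at depth $L$. Let $K$ be the set of vertices that lie on a two-way infinite path of $F$. Its density $\kappa_j$ tends to zero. Suppose that heavy arcs occur with positive probability. By the claim, each heavy arc starts two distinct infinite descending paths in $F$, so $\kappa_j>0$.

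Every $v\in K$ has at least two neighbors in $K$. Take an edge at $v$ on a two-way infinite path of $F$. In one of its orientations $f$, it descends in $F$ to a heavy arc within depth $L$. From there two infinite descending paths of $F$ separate, at a vertex $z$ within distance $2L$ of $v$. A third infinite path of $F$ leaves $z$ through $f$ and follows the original two-way infinite path. So $z$ has at least three neighbors in $K$. Consequently,
$$d\avg_e\P(e\subseteq K)\geq\Big(2+\frac1{|B_{2L}|}\Big)\kappa_j.$$
For large $j$ this contradicts Lemma~\ref{typical}(b) with $c=1/(4|B_{2L}|)$.

Hence for large $j$ there are almost surely no heavy arcs. Iterating \eqref{eq:c1} gives $h_e=1$ for all $e$. Now condition $\nu_j$ on the spins outside a growing ball. The conditional law on a fixed finite subtree is proportional to $w_{t_j}$ times the messages entering the subtree, so it converges to the marginal of $\mu_{t_j}$. Thus $\nu_j=\mu_{t_j}$.
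\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By Lemma~\ref{unique}, $\psi\leq0$ and $\psi(0)=0$. Suppose that $\psi(t)=0$ for some $t<1$. Then there is a $\delta\in(0,1-t)$ such that, for each $t'\in[t,t+\delta]$, every pair attaining $\psi(t')$ has law $\mu_{t'}$. Otherwise there would be maximizers $(\nu_j,s_j)$ at parameters $t_j\to t$ with $\nu_j\neq\mu_{t_j}$. A subsequence would converge to a maximizer at $t$, whose law is $\mu_t$ by Lemma~\ref{unique}. This contradicts Lemmas~\ref{gibbs} and \ref{rigid}.

For $t',t''\in[t,t+\delta]$, use a maximizer at $t'$ as a competitor at $t''$. This gives
$$\psi(t'')\geq\psi(t')-\frac d2D(\theta_{t'}\|\theta_{t''})\geq\psi(t')-C(t''-t')^2,$$
with $C$ uniform on the interval. Taking finer and finer subdivisions shows that $\psi=0$ on $[t,t+\delta]$. As $\psi$ is continuous, it vanishes on $[0,1)$.

By Lemma~\ref{unique}, $(\mu_t,-U_t(\mu_t))\in\K$ for every $t<1$. Since $z\ln z$ is continuous at zero, these pairs converge to $(\mu_1,s^*)$ as $t\to1$.
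\end{proof}

\section{Hard constraints}

We now deduce Theorem~\ref{main} and its corollaries. Call an edge $uv$ \emph{valid} in $x$ if $W(x_u,x_v)>0$, and call $x$ valid if all its edges are. A rule given by Theorem~\ref{local} may leave a small proportion of invalid edges. We will repair them while changing few spins.

An arc $e=(u,v)$ is \emph{$R$-free} in $x$ if, for every $y\in\Omega_v$, there is a valid configuration on $\{v\}\cup(T_e\cap B_R(u))$ that gives $y$ to $v$ and agrees with $x$ at the vertices of $T_e$ at distance $R$ from $u$. Let $\beta_R$ be the maximum over arcs of the $\mu_1$-probability of not being $R$-free.

\begin{Lemma}\label{free}
For every $a>1$ we have $\liminf_{R\to\infty}a^R\beta_R=0$.
\end{Lemma}

\begin{proof}
By \eqref{eq:lik}, $e$ is $R$-free if $h_e^R$ has no zeros. So $\beta_R\to0$ by Lemma~\ref{nonrec}.

The bipartite graph of valid pairs between $\Omega_1$ and $\Omega_2$ is connected. Otherwise $W$ would preserve the norm of the centered indicator of a component, contrary to Lemma~\ref{basic}(b). So there is an even $\ell\geq2$ such that any two spins on the same side are joined by a valid walk of length $\ell$.

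Let $x$ be valid, and suppose that all descendants of $e=(u,v)$ at depth $\ell$, except possibly one arc $f$, are $R$-free. We show that $e$ is $(R+\ell)$-free. Given $y$, put a valid walk from $y$ to $x_z$ on the path from $v$ to the head $z$ of $f$, and keep $x$ on $T_f$. Extend validly to all vertices of $T_e$ within distance $\ell$ of $v$. Then use the freeness of the other descendants.

The branches of the descendants at depth $\ell$ are independent given the spins at their heads. Given these spins, each descendant fails to be $R$-free with probability at most $\beta_R/\pi_{\min}$, where $\pi_{\min}$ is the smallest positive value of $\pi_1$ and $\pi_2$. Hence $\beta_{R+\ell}\leq(d^\ell/\pi_{\min})^2\beta_R^2$. Since $\beta_R\to0$, the decay is doubly exponential along an arithmetic progression.
\end{proof}

To keep different repairs apart, we enlarge the set to be repaired. The \emph{$L$-closure} $\cl_L(S)$ of a vertex set $S$ is its smallest superset that contains every path of length at most $L$ between two of its vertices. It is obtained by repeatedly adding a path of length between $2$ and $L$ whose ends are in the current set and whose interior is outside it. Large girth alone does not prevent a small set from having a huge closure. The next lemma shows that, for a set produced by a local rule, this can be avoided at a subexponential cost.

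We use two standard tools. The first is McDiarmid's inequality \cite{Mc}. If a function of $n$ independent labels changes by at most $b$ when one label changes, then it exceeds its mean by $an$ with probability at most $\exp(-2a^2n/b^2)$, and the same holds for the lower tail. The second is the local lemma \cite{AS}. Suppose that each of $m$ events has probability at most $z\leq 1/4$ and is mutually independent of all but at most $1/(4z)$ of the others. Then none of them occurs with probability at least $(1-2z)^m$.

\begin{Lemma}\label{closure}
There is a constant $A=A(d)$ with the following property. Let $L\geq2$ and $0<\delta\leq A^{-L}$. Suppose that a local rule produces a vertex set $S$ with $\P(v\in S)\leq\delta$ on both sides. Then for every $\eta>0$, every $n$-vertex $d$-regular bipartite graph whose girth is large enough in terms of the rule, $L$, $\delta$ and $\eta$ satisfies
$$\P\big(|\cl_L(S)|\leq A^L\delta n\big)\geq e^{-\eta n}.$$
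\end{Lemma}

\begin{proof}
We use two activation processes on arcs. In both, the arcs with tail in $S$ are active at time $0$, and active arcs stay active. In the \emph{slow} process, an arc becomes active one step after it has two incomparable active descendants at depth at most $L$. The \emph{fast} process is the same with $2L$ in place of $L$. Let $\tau(e)\in\{0,1,\dots,\infty\}$ be the activation time of $e$ in the fast process. The event $\tau(e)\leq k$ depends only on the part of $S$ in the branch of $e$ up to depth $2Lk$.
\medskip

\emph{Step 1. Every vertex of $\cl_L(S)$ is the tail of a slowly activated arc.} We show by induction that, in addition, every arc leaving the current set is slowly activated. Suppose that the path $v_0\dots v_k$ is added. The arcs $(v_0,v_1)$ and $(v_k,v_{k-1})$ leave the current set. If $0<i<k$ and $u$ is a neighbor of $v_i$ off the path, then these two arcs are incomparable descendants of $(v_i,u)$ at depth at most $L$. So $(v_i,u)$ is slowly activated. Such a $u$ exists because $d\geq3$.
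\medskip

\emph{Step 2. For each $k$, if the girth is large, the expected number of arcs with $\tau\leq k$ is at most $50Ld^{2L+2}\delta n$.} This expectation divided by $n$ does not depend on the graph. By (R1) and (R3) we may therefore use arbitrarily large graphs in which (R3) holds with $c=1/(16L)$. By Chebyshev's inequality it suffices to bound the number of these arcs when $|S|\leq2\delta n$.

Construct $\cl_{8L}(S)$ one path at a time. After $m$ steps the current set $S'$ has at most $|S|+8Lm$ vertices and spans at least $|S'|-|S|+m$ edges. If $A$ is large, (R3) applies to $S'$ as long as $m\leq4|S|$. It gives $m\leq|S|+c|S'|$, and so $m\leq3|S|$. Hence the construction stops within $3|S|$ steps, and $|\cl_{8L}(S)|\leq50L\delta n$.

Every arc with $\tau<\infty$ has a descendant at depth at most $2L$, possibly itself, whose tail lies in $\cl_{8L}(S)$. This follows by induction on $\tau$. Indeed, the two incomparable descendants that activate the arc supply two vertices of $\cl_{8L}(S)$ at depth at most $4L$. The path between them lies in $\cl_{8L}(S)$ and contains their branching vertex, which has depth less than $2L$. Thus at most $d^{2L+2}|\cl_{8L}(S)|$ arcs have $\tau<\infty$.
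\medskip

\emph{Step 3. Let $k\geq1$, and let $e$ be slowly activated with $\tau(e)\geq k+1$. Then $e$ has two incomparable descendants at depth at most $2L$ that are slowly activated before $e$ and have $\tau\geq k$.} Let $f,f'$ be the descendants that activate $e$ in the slow process. As $\tau(e)\geq2$, one of them, say $f$, is not active at time $0$. Let $f_1,f_2$ activate $f$ in the slow process. Then $f_1,f_2,f'$ are pairwise incomparable descendants of $e$ at depth at most $2L$. At most one of them has $\tau\leq k-1$, since otherwise $\tau(e)\leq k$.
\medskip

\emph{Step 4. The local lemma.} Let $R_0$ be the radius of the rule and $N=|B_{2R_0}|$. On $T$, the probability that $k_0\leq\tau(e)<\infty$ tends to zero as $k_0\to\infty$. Fix $k_0\geq1$ such that it is at most $(2d^{4L+2})^{-N}$ for every arc. Let $j$ be large, put $k_1=k_0+j$, and let the girth be large in terms of $j$.

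A \emph{pattern} below $e$ is obtained from $\{e\}$ in $j$ rounds. In each round every current arc is replaced by two incomparable descendants at depth at most $2L$. A pattern consists of $2^j$ pairwise incomparable arcs, and there are at most $d^{(4L+2)2^j}$ patterns below $e$. Let $\mathcal E_e$ be the event that all arcs of some pattern below $e$ satisfy $k_0\leq\tau\leq k_1$.

The arcs of a pattern have disjoint branches. We can select at least $2^j/N$ of them whose tails, and hence whose branches, are at pairwise distances greater than $2R_0$. For these arcs the events $k_0\leq\tau\leq k_1$ depend on disjoint sets of labels. Therefore
$$\P(\mathcal E_e)\leq d^{(4L+2)2^j}(2d^{4L+2})^{-2^j}=2^{-2^j}.$$
The event $\mathcal E_e$ depends only on labels within distance $O(j)$ of $e$. So it is independent of all but $C^j$ of the other events, where $C$ does not depend on $j$. For large $j$ the local lemma gives
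\begin{equation}\label{eq:lll}
\P(\text{no }\mathcal E_e\text{ occurs})\geq\big(1-2^{1-2^j}\big)^{dn}.
\end{equation}

Suppose that some slowly activated arc has $\tau>k_1$, and let $e$ be a first such arc in the slow process. All arcs slowly activated before $e$ have $\tau\leq k_1$. Applying Step~3 for $j$ rounds shows that $\mathcal E_e$ occurs. So, by Step~1, on the event in \eqref{eq:lll} we have
$$|\cl_L(S)|\leq\#\{e:\tau(e)\leq k_1\}.$$
By Step~2 and McDiarmid's inequality, after increasing $C$, the right side exceeds $(50Ld^{2L+2}+1)\delta n$ with probability at most $\exp(-2\delta^2C^{-2j}n)$. Choose $j$ large and then the girth, and hence $n$, large. Subtracting this probability from \eqref{eq:lll} then leaves at least $e^{-\eta n}$. Finally, $50Ld^{2L+2}+1\leq A^L$ if $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $0<\varepsilon<1/4$. By Lemma~\ref{free} we can choose $R\geq1$ and $\delta>d\beta_R$ such that, with $L=2R+2$,
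$$d^{R+1}A^L\delta\leq\varepsilon.$$
Call a vertex \emph{bad} if it lies on an invalid edge or is the tail of an arc that is not $R$-free. Under $\mu_1$ this has probability less than $\delta$.

Replace the zeros of $W$ by ones, and let $w^+$ and $U^+$ be the corresponding versions of $w_1$ and $U_1$. Then $U^+$ is continuous, $U^+(\mu_1)=-s^*$, and $w^+=w_1$ on valid configurations. By Theorem~\ref{local} there is a rule $\varphi$ under which each vertex is bad with probability at most $\delta$, and which satisfies $s(\varphi)+U^+(\nu_\varphi)>-\varepsilon$. Let $H$ have $n$ vertices and sufficiently large girth, and put $X=X^H$. Then
\begin{equation}\label{eq:almost}
\Ent(X)+\E\ln w^+(X)\geq-\varepsilon n.
\end{equation}

Let $S$ be the set of bad vertices and $\overline S=\cl_L(S)$. For each arc $e=(u,v)$ with $u\notin\overline S$ and $v\in\overline S$, let $P_e$ be its branch up to distance $R$ from $u$. The sets $P_e$ are disjoint from $\overline S$ and from each other. Otherwise there would be a cycle of length at most $L$, or a path of length at most $L$ that has both ends in $\overline S$ and is not contained in it.

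Fix a valid pair of spins, and give every vertex of $\overline S$ the member of this pair that belongs to its side. Each of the above arcs $e=(u,v)$ is $R$-free, because $u$ is not bad. So we can recolor $P_e$ validly and compatibly with the new spin of $v$, without changing its last level. The resulting configuration is valid: every edge lies in $\overline S$, or lies in one of the recolored trees $P_e\cup\{v\}$, or joins two unchanged vertices that are not bad. We have changed at most $d^{R+1}|\overline S|$ spins.

Let $Y$ be a valid configuration nearest to $X$ in Hamming distance, and let $\Delta$ be this distance. The set $S$ is produced by a local rule. By Lemma~\ref{closure}, for any fixed $\eta>0$ we have $\P(\Delta\leq\varepsilon n)\geq e^{-\eta n}$ once the girth is large. Changing one label changes $\Delta$ by at most a constant $b=b(\varphi)$. Taking $\eta<2\varepsilon^2/b^2$, McDiarmid's inequality shows that $\E\Delta\leq2\varepsilon n$.

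Fano's inequality, applied at each vertex, gives $\Ent(X\mid Y)=O(\varepsilon\ln(1/\varepsilon))n$. Also $\E|\ln w^+(X)-\ln w^+(Y)|=O(\varepsilon)n$. The implied constants depend only on $G$ and $d$. By Jensen's inequality and \eqref{eq:almost},
$$\ln Z(H)\geq\Ent(Y)+\E\ln w_1(Y)\geq-O(\varepsilon\ln(1/\varepsilon))\,n.$$
As $\varepsilon$ was arbitrary, the theorem follows from \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{value}]
The lower bound is Theorem~\ref{main}. The upper bound is the first moment computation of \cite{GSV}. For any distribution $\rho$ on the pairs with $a_{ij}>0$, Jensen's inequality gives
$$\E_\rho\ln a_{ij}+\Ent(\rho)-\frac{\Ent(\rho_1)+\Ent(\rho_2)}p=\E_\rho\ln\frac{a_{ij}(\rho_1(i)\rho_2(j))^{1/p}}{\rho(i,j)}\leq\ln M.$$
There are only polynomially many empirical laws, so (R2) yields $\E\hom(\mathbf H_n,G)\leq n^{O(1)}\Phi_d(G)^n$. By (R1), the same bound holds after conditioning on girth at least $g$.
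\end{proof}

\begin{proof}[Proof of Corollary~\ref{sido}]
Let $H$ be $d$-regular and put $\sigma=\hom(K_2,G)/q^2$. The right side of \eqref{eq:sid} is $(q\sigma^{d/2})^{v(H)}$. If $\sigma=1$ or $d\leq1$, then \eqref{eq:sid} is an equality. If $d=2$, then $H$ is a union of even cycles. In this case \eqref{eq:sid} holds because $\hom(C_{2k},G)$ is the sum of the $2k$-th powers of the eigenvalues of $G$, the largest of which is at least $q\sigma$. If $\sigma<1$ and $d$ is so large that $q\sigma^{d/2}\leq1$, then \eqref{eq:sid} follows from $\hom(H,G)\geq1$.

Finitely many degrees $d\geq3$ remain. For these, the first statement follows from Theorem~\ref{main} and $\Phi_d(G)\geq q\sigma^{d/2}$. If $G$ is not regular, then the uniform distributions violate \eqref{eq:marg}, so they are not maximizers. Thus $\Phi_d(G)>q\sigma^{d/2}$, and Theorem~\ref{main} with a small $\varepsilon$ gives \eqref{eq:sid}.
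\end{proof}

\begin{Rem}
Let $G$ be $r$-regular with second largest singular value greater than $r/(d-1)$. By Lemma~\ref{basic}(b), the uniform distributions are again not maximizers. So \eqref{eq:sid} holds with an exponential surplus for all $d$-regular bipartite graphs of large girth.
\end{Rem}

\begin{Rem}
Suppose that $\hom(H,G)^2\geq\hom(H',G)$ for every bipartite $H$ and every $2$-lift $H'$ of $H$. Csikv\'ari \cite{C} proved that the limit in Corollary~\ref{value} is then a lower bound for all $d$-regular bipartite graphs. Hence for every such target, $\hom(H,G)\geq\Phi_d(G)^{v(H)}$ holds with no girth assumption.
\end{Rem}

\section{Concluding remarks}

We have determined the smallest exponential growth rate at large girth, but we have not shown that it is the only one. Does $\hom(H_n,G)^{1/v(H_n)}$ converge to $\Phi_d(G)$ for every target and every sequence of $d$-regular bipartite graphs with girth tending to infinity? Our upper bounds apply only to random graphs and to local rules.

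It is also natural to ask whether regularity is needed in the first statement of Corollary~\ref{sido}, and whether $g$ can be chosen independently of $G$ if the error is allowed to be a factor $1+\varepsilon$ in the exponent $e(H)$. Finally, when the uniform distributions maximize \eqref{eq:phi}, we do not know whether \eqref{eq:sid} holds without any error factor at large girth.

\begin{thebibliography}{99}

\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and hypercontraction of the Markov operator, Ann. Probab. 4 (1976).

\bibitem{AS} N. Alon and J. Spencer, The Probabilistic Method, 4th ed., Wiley, 2016.

\bibitem{BS} \'A. Backhausz and B. Szegedy, On large-girth regular graphs and random processes on trees, Random Structures Algorithms 53 (2018).

\bibitem{BG} A. Bandyopadhyay and D. Gamarnik, Counting without sampling: asymptotics of the log-partition function for certain statistical physics models, Random Structures Algorithms 33 (2008).

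\bibitem{BBC} F. Bencs, M. Borb\'enyi and P. Csikv\'ari, Random cluster model on regular graphs, Comm. Math. Phys. 399 (2023).

\bibitem{B1} L. Bowen, A measure-conjugacy invariant for free group actions, Ann. of Math. 171 (2010).

\bibitem{B2} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, Groups Geom. Dyn. 4 (2010).

\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov, An approximate version of Sidorenko's conjecture, Geom. Funct. Anal. 20 (2010).

\bibitem{C} P. Csikv\'ari, Extremal regular graphs: the case of the infinite regular tree, arXiv:1612.01295.

\bibitem{CL} P. Csikv\'ari and Z. Lin, Sidorenko's conjecture, colorings and independent sets, Electron. J. Combin. 24(1) (2017), P1.2.

\bibitem{CRS} P. Csikv\'ari, N. Ruozzi and S. Shams, Markov random fields, homomorphism counting, and Sidorenko's conjecture, IEEE Trans. Inform. Theory 68 (2022).

\bibitem{DM} A. Dembo and A. Montanari, Ising models on locally tree-like graphs, Ann. Appl. Probab. 20 (2010).

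\bibitem{DMSS} A. Dembo, A. Montanari, A. Sly and N. Sun, The replica symmetric solution for Potts models on $d$-regular graphs, Comm. Math. Phys. 327 (2014).

\bibitem{GSV} A. Galanis, D. \v{S}tefankovi\v{c} and E. Vigoda, Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region, J. ACM 62 (2015).

\bibitem{Ho} R. Holley, Free energy in a Markovian model of a lattice spin system, Comm. Math. Phys. 23 (1971).

\bibitem{Mc} C. McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics 1989, Cambridge Univ. Press.

\bibitem{MWW} E. Mossel, D. Weitz and N. Wormald, On the hardness of sampling independent sets beyond the tree threshold, Probab. Theory Related Fields 143 (2009).

\bibitem{O} OpenAI, A counterexample to Sidorenko's conjecture, preprint, September 2026, github.com/openai/math.

\bibitem{R1} N. Ruozzi, The Bethe partition function of log-supermodular graphical models, Advances in Neural Information Processing Systems 25 (2012).

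\bibitem{R2} N. Ruozzi, Beyond log-supermodularity: lower bounds and the Bethe partition function, Proc. Uncertainty in Artificial Intelligence (2013).

\bibitem{Sh} C. Shriver, Free energy, Gibbs measures, and Glauber dynamics for nearest-neighbor interactions on trees, arXiv:2011.00653.

\bibitem{Si} A. Sidorenko, A correlation inequality for bipartite graphs, Graphs Combin. 9 (1993).

\bibitem{SS} A. Sly and N. Sun, Counting in two-spin models on $d$-regular graphs, Ann. Probab. 42 (2014).

\end{thebibliography}

\end{document}
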